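\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{maincenter}{Theorem~\ref{thrm:center}}
\newtheorem*{mainsquare}{Theorem~\ref{thrm:square}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Perm}{\mathcal{P}}
\newcommand{\HF}{\mathcal{U}}
\newcommand{\Proj}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Inv}{\mathscr{S}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\Obs}{\mathscr{L}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\End}{End}
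\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title{Centers and direct squares of groups of type $\F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group of type $\F_\infty$ whose center is not finitely generated, and in fact contains every countable abelian group. The same group is isomorphic to its own direct square and contains every finitely presented group. It is a Thompson-like group, built by lifting a wreath recursion to a cover that need not act faithfully. Its finiteness properties come from a contractible complex of disks, together with diagonal relations realized by linear algebra over $\FF_2$ and $\FF_3$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

In this paper we use Thompson-like groups to settle two existence problems about finiteness properties, one concerning centers and one concerning direct products. Recall that \emph{type $\F_n$} asks for a classifying space with finitely many cells in dimensions at most $n$, and \emph{type $\FP_n$} for a projective resolution of the trivial module that is finitely generated in degrees at most $n$. Types $\F_\infty$ and $\FP_\infty$ ask this for every $n$. A group is of type $\F_\infty$ exactly when it is finitely presented and of type $\FP_\infty$.

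The first problem is whether the center of a group of type $\F_\infty$ must be finitely generated. Abels \cite{abels79} found a finitely presented group with center $\Z[1/p]$, and larger matrices give such a group of type $\F_n$ for each finite $n$ \cite{abelsbrown87}. None of these groups is of type $\FP_\infty$. Ould Houcine \cite{ouldhoucine07} constructed a finitely presented group whose center contains every countable abelian group. Very recently, Bartholdi--Mikhailov \cite{bartholdi26} and OpenAI \cite{openai26} extended Higman's embedding theorem to types $\F_n$ and $\F_\infty$ respectively. Hence every countable abelian group is a subgroup of a group of type $\F_\infty$, but these theorems do not make it a central subgroup. As far as we know, the problem has remained open even for type $\FP_\infty$.

The second problem is to find the best finiteness properties that a non-trivial group $G\cong G\times G$ can have. Finitely generated examples are due to Tyrer Jones \cite{tyrerjones74} and Meier \cite{meier82}, and one with property (T) appears in \cite{kazhdan26}. The question for finitely presented groups is usually attributed to Hirshon; see \cite{hirshon86}. Baumslag and Miller \cite{baumslagmiller88} found a finitely presented group that maps onto its square. Our concern is with the higher dimensions, where we know of no earlier example even of type $\FP_3$. Our main results are the following.

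\begin{mainsquare}
Every countable group $K$ embeds in a group $G$ of type $\FP_\infty$ such that $G\cong G\times G$ and the center of $G$ contains every countable abelian group. If $K$ is recursively presented then $G$ can be taken to be of type $\F_\infty$.
\end{mainsquare}

\begin{maincenter}
There is a group of type $\F_\infty$ whose center contains every countable abelian group. It can be chosen to be isomorphic to its direct square and to contain every finitely presented group.
\end{maincenter}

In particular there is a non-contractible aspherical complex $Y$, with finitely many cells in each dimension, such that $Y\simeq Y\times Y$. One cannot ask for $Y$ to be finite, since a non-trivial group isomorphic to its square has torsion or contains $\Z^n$ for all $n$. Our groups have torsion, and we do not compute their centers exactly.

The construction has a parallel in the work of Skipper and Zaremsky on braided self-similar groups \cite{skipperzaremsky}. They lift the wreath recursion of the Grigorchuk group to a cover that no longer acts faithfully on the tree, and form a Thompson-like group from the lifted recursion. Using complexes of disjoint disks, they show that this group is of type $\F_\infty$ although the cover is not. Like them, we form a Thompson-like group, but from a different kind of cover. Instead of introducing braids, we keep only finitely many of the relations of a certain permutation group, chosen so that its recursions still lift. Our disks are the pieces of the resulting Thompson-like structure, rather than disks in a surface.

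Several other ideas are borrowed. That a finite system of diagonal relations can kill the obstruction to type $\FP_{n+1}$ is due to Bartholdi--Mikhailov \cite{bartholdi26}, building on the mitotic groups of \cite{bdh80}; a group for which all degrees are handled at once first appeared in \cite{openai26}. We need a system that is compatible with our recursions, so we construct a different one, and we do not use the theorems of those papers. Endomorphisms conjugate to their squares were studied in \cite{freydheller93}, and our wreath recursion is the identity defining an infinite sum ring \cite{wagoner72}. Proposition~\ref{prop:descent} is in the spirit of the finite presentations of Steinberg groups in \cite{krsticmccool99}. Shrinking vertices to prove high connectivity follows \cite{szymikwahl19}.

The paper has four sections. Section~\ref{sec:perms} introduces a permutation group with two recursions. Section~\ref{sec:lift} lifts them, defines the Thompson-like group, and exhibits its direct factors and central elements. Section~\ref{sec:disks} treats the complex of disks, and Section~\ref{sec:fin} proves the main theorems.

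\section{Recursions on a group of bounded permutations}\label{sec:perms}

Throughout, $\Lambda$ is the direct sum of countably many copies of $\Q\oplus\Q/\Z$. This group is recursively presented, and it contains every countable abelian group, as one sees by taking divisible hulls. We write $\ad(c)(g)=cgc^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$, and $\N$ contains $0$.

\subsection{Graded sets}

A \emph{grade} is a finite subset of $\N$ containing $0$. The distance between two grades is their Hausdorff distance.

\begin{definition}[Graded set, bounded]
A \emph{graded set} is a countable $\Lambda$-set $Y$ with a $\Lambda$-invariant function $\gr$ from $Y$ to the set of grades. Subsets of graded sets are always $\Lambda$-invariant, and maps are always $\Lambda$-equivariant. \emph{Embeddings} and \emph{isomorphisms} must also preserve grades. A partial bijection is \emph{bounded} if it moves grades a uniformly bounded distance.
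\end{definition}

The action of $\Lambda$ will supply the center, and the grades will let us make disks disjoint. Tuples, finite sets, and finitely supported functions inherit an action of $\Lambda$. The grade of such an object is the union of $\{0\}$ with the grades of its entries, its members, or the points of its support. Taking unions does not increase Hausdorff distance, so bounded permutations induce bounded permutations on these objects. An ordinary set, such as $\Z$, is given the trivial action and the grade $\{0\}$. For a countable abelian group $W$, let $W^{(Y)}$ be the graded set of finitely supported functions $Y\to W$.

Let $Y^\circ$ be the set of points of $Y$ with trivial stabilizer in $\Lambda$. Call $Y$ \emph{large} if $Y=Y^\circ$ and each grade occurs on infinitely many orbits. Any two large sets are isomorphic. Fix a large set $M$, and put
\[
L=M\sqcup M/\Lambda,\qquad \Omega=\Z\times M,\qquad \Omega_i=\{i\}\times M .
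\]
We call the $\Omega_i$ the \emph{fibers} of $\Omega$.

\begin{definition}[Admissible]
An \emph{admissible map} is a bounded partial bijection $f$ of $\Omega$ that sends each fiber into itself. Its inverse is denoted $f^*$. It is an \emph{isometry} if it is defined everywhere, a \emph{projection} if it is the identity map of a subset, and \emph{constant} if it is the product of the identity of $\Z$ with a map of $M$. The group of admissible permutations is denoted $\Perm$.
\end{definition}

We view admissible maps as operators on the vector space $E=\FF_3^{(\Omega)}$, sending basis vectors outside the domain to $0$. Two homomorphisms to $\Perm$ are \emph{conjugate} if they differ by some $\ad(c)$ with $c\in\Perm$.

\subsection{The wreath recursion}

Fix an isomorphism $M\cong L\times\Omega$, so that $\Omega=\Z\times L\times\Omega$. For $r\in\End(E)$, let $\Phi(r)$ be the operator that applies $r$ in the last coordinate. Then $\Phi$ is a ring endomorphism that takes admissible maps to admissible maps. An isomorphism $L\times\Z\times L\cong L$ yields $c\in\Perm$ with $\Phi\Phi=\ad(c)\Phi$ on $\End(E)$.

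Choose distinct $\Lambda$-fixed points $\ell_0,\ell_1,\ldots\in L$ of grade $\{0\}$. Define isometries $s_0$ and $s_1$ by
\[
s_0(\omega)=(i,\ell_0,\omega),\qquad s_1(i,\ell_k,\omega)=(i,\ell_{k+1},\omega)\qquad(\omega\in\Omega_i),
\]
where $s_1$ fixes all points not of the displayed form. These preserve grades and identify each fiber with two copies of itself. Writing $r\oplus r'=s_0rs_0^*+s_1r's_1^*$, we have, for all admissible $r$,
\begin{equation}\label{eq:recursion}
s_i^*s_j=\delta_{ij},\qquad s_0s_0^*+s_1s_1^*=1,\qquad \Phi(r)=r\oplus\Phi(r).
\end{equation}
We call the last identity the \emph{wreath recursion}.

\begin{lemma}\label{lem:pieces}
Every admissible map $f$ is a finite sum $\sum g_jb_j$, with $g_j\in\Perm$ and $b_j$ projections, whose summands have disjoint domains and disjoint ranges.
\end{lemma}

\begin{proof}
Split $f$ into the four maps $s_is_i^*fs_js_j^*$. When $i\ne j$ the domain and range are disjoint, so the map extends to an admissible involution. When $i=j$, compose with $s_0s_1^*+s_1s_0^*$ to reduce to the previous case.
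\end{proof}

\subsection{Hereditarily finite sets}

For a graded set $Y$, let $\HF(Y)$ be the graded set of hereditarily finite sets over the atoms $Y\sqcup L$. This is the smallest set that contains the atoms and has each of its own finite subsets as an element. If a group $J$ acts on $Y$, then it acts on $\HF(Y)$, fixing the atoms in $L$. For graded sets with $J$-actions, write $Y'\preceq Y$ if $Y'$ embeds $J$-equivariantly in $\HF(Y)$.

\begin{lemma}\label{lem:absorb}
The following hold, with all maps $J$-equivariant.
\begin{enumerate}
\item The class of all $Y'\preceq Y$ contains $Y$, and contains $\Z$ and $L$ with the trivial $J$-action. It is closed under finite products, finite disjoint unions, $Y'\mapsto W^{(Y')}$, and $Y'\mapsto\HF(Y')$. In particular $\preceq$ is transitive.
\item If $Y\preceq Y'\preceq Y$ then $\HF(Y)^\circ\cong\HF(Y')^\circ$.
\item If $Y'\preceq Y$ is a free $\Lambda$-set containing a copy of $\HF(Y)^\circ$, then $Y'\cong\HF(Y)^\circ$.
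\end{enumerate}
\end{lemma}

\begin{proof}
The usual set-theoretic codes for integers, ordered pairs, and graphs of functions are equivariant and preserve grades. To embed $\HF(\HF(Y))$ in $\HF(Y)$, code an atom $u\in\HF(Y)$ by $(0,u)$, an atom $\ell\in L$ by $(1,\ell)$, and, recursively, a set by $(2,S)$, where $S$ is the set of codes of its members. This proves (1). In (2) and (3) we now have embeddings in both directions. The Cantor--Bernstein bijection built from them is equivariant and preserves grades.
\end{proof}

\begin{definition}[The recursion $\lambda$]
Fix an isomorphism $M\cong\HF(\Omega)^\circ$. For $g\in\Perm$, let $\lambda(g)\in\Perm$ be the constant permutation given by the action of $g$ on $\HF(\Omega)^\circ$.
\end{definition}

For a homomorphism $\varphi\colon J\to\Perm$, write $\Omega^\varphi$ for $\Omega$ with the resulting $J$-action.

\begin{corollary}\label{cor:conjugate}
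If $\Omega^\varphi\preceq\Omega^\psi\preceq\Omega^\varphi$ then $\lambda\varphi$ and $\lambda\psi$ are conjugate. Moreover, each of the following endomorphisms of $\Perm$ is conjugate to $\lambda$:
\[
\lambda\lambda,\qquad \lambda\Phi,\qquad \Phi\lambda,\qquad \lambda'\colon g\mapsto 1\oplus\lambda(g),\qquad \lambda''\colon g\mapsto g\oplus\lambda(g).
\]
\end{corollary}

\begin{proof}
The first claim is Lemma~\ref{lem:absorb}(2). It covers $\lambda\lambda$ and $\lambda\Phi$, since $\Z\times\HF(\Omega)^\circ$ and $\Z\times L\times\Omega$ contain $\Omega$ and are $\preceq\Omega$. For the other three endomorphisms, the $i$th fiber is $L\times\Z\times\HF(\Omega)^\circ$, $M\sqcup\HF(\Omega)^\circ$, or $\Omega_i\sqcup\HF(\Omega)^\circ$ respectively. Apply Lemma~\ref{lem:absorb}(3) to each fiber.
\end{proof}

\subsection{Diagonal relations}

We say that homomorphisms satisfy the \emph{diagonal relation} $\varphi=\varphi_1\cdot\varphi_2$ if the images of $\varphi_1$ and $\varphi_2$ commute and $\varphi(g)=\varphi_1(g)\varphi_2(g)$ for all $g$.

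\begin{proposition}\label{prop:diagonal}
Let $q$ be a prime. There are finitely many conjugates $\lambda_0,\lambda_1,\ldots$ of $\lambda$, and finitely many diagonal relations $\lambda_k=\lambda_i\cdot\lambda_j$ among them, such that in any abelian group the corresponding equations $m_k=m_i+m_j$ imply $qm_0=0$.
\end{proposition}

\begin{proof}
Let $W$ be an $\FF_q$-vector space of countably infinite dimension. A non-zero idempotent $\varepsilon\in\End(W)$ gives an isomorphism of graded sets
\[
W^{(\Omega)}\cong(\varepsilon W)^{(\Omega)}\times((1-\varepsilon)W)^{(\Omega)} .
\]
Let $g\in\Perm$ act on the first factor only, that is, as $g\otimes\varepsilon+1\otimes(1-\varepsilon)$. Using one fixed isomorphism $M\cong(W^{(\Omega)}\times L)^\circ$, we get a constant permutation $\varphi_\varepsilon(g)\in\Perm$. We have $\Omega\preceq\Omega^{\varphi_\varepsilon}\preceq\Omega$, so $\lambda\varphi_\varepsilon$ is conjugate to $\lambda$. If $\varepsilon\varepsilon'=\varepsilon'\varepsilon=0$ then $\lambda\varphi_{\varepsilon+\varepsilon'}=\lambda\varphi_\varepsilon\cdot\lambda\varphi_{\varepsilon'}$. It therefore suffices to deduce $qm(\varepsilon)=0$, for some $\varepsilon$, from finitely many equations $m(\varepsilon+\varepsilon')=m(\varepsilon)+m(\varepsilon')$ of this kind. Write $\equiv$ for congruence modulo the elements killed by $q$.

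Suppose $W=W_0\otimes\FF_q^3$. For a vector $a\in\FF_q^3$ and a covector $\xi$ with $\xi(a)=1$, put $m(a,\xi)=m(1\otimes a\xi)$. Let $a_1,a_2,a_3$ be any basis, with dual basis $\eta_1,\eta_2,\eta_3$, and let $\xi_1=\eta_1+x\eta_3$ and $\xi_2=\eta_2+y\eta_3$ for $x,y\in\FF_q$. Both sides of
\[
a_1\xi_1+a_2\xi_2=a_1(\xi_1+\xi_2)+(a_2-a_1)\xi_2
\]
are sums of orthogonal idempotents. Applying $m$ gives an equation of the form $f(x)+g(y)=h(x+y)$, where $f(x)=m(a_1,\eta_1+x\eta_3)$. Thus $f(x+1)-f(x)$ is independent of $x$, and summing over $x$ shows that it is killed by $q$. We conclude that
\[
m(a_1,\eta_1)\equiv m(a_1,\eta_1+\eta_3).
\]
Since the basis was arbitrary, the class of $m(a,\xi)$ does not change when we change $\xi$ alone. By the transposed argument, it does not change when we change $a$ alone. Hence
\[
m(a_1,\eta_1)\equiv m(a_1,\eta_1+\eta_3)\equiv m(a_3,\eta_1+\eta_3)\equiv m(a_3,\eta_3).
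\]

This shows that any three orthogonal idempotents of infinite rank with sum $1$ have congruent values of $m$. Now take four orthogonal idempotents $\varepsilon_1,\dots,\varepsilon_4$ of infinite rank with sum $1$. Each of $m(\varepsilon_1)$, $m(\varepsilon_2)$, and $m(\varepsilon_1+\varepsilon_2)$ is congruent to $m(\varepsilon_3)$, so $m(\varepsilon_3)\equiv0$. Only finitely many equations were used.
\end{proof}

\section{Lifting the recursions}\label{sec:lift}

\subsection{The cover}\label{ssec:cover}

For $\varphi,\psi\in\{\lambda,\Phi\}$, Section~\ref{sec:perms} provides $c_{\varphi\psi}\in\Perm$ with
\begin{equation}\label{eq:closure}
\varphi\psi=\ad(c_{\varphi\psi})\,\chi,
\end{equation}
where $\chi=\Phi$ if $\varphi=\psi=\Phi$, and $\chi=\lambda$ otherwise. These identities will let us lift both recursions to a finitely presented group.

Let $\Proj$ be a finite set of projections, and let $\Sigma\subseteq\Perm$ be a finite set containing the $c_{\varphi\psi}$. Let $F$ be the free group on symbols $\sigma$, $\lambda\sigma$, $\Phi\sigma$ for $\sigma\in\Sigma$. These are the \emph{permutation generators}. The \emph{projection generators} are symbols $b$, $\Phi b$ for $b\in\Proj$. Let $F^\pm$ be the free product of $F$ with one group $\langle\iota_b\rangle$ of order two for each projection generator $b$. We identify $b$ with the idempotent $\iota_b-1\in\FF_3[F^\pm]$. Evaluating the symbols gives homomorphisms $F\to\Perm$ and $\FF_3[F^\pm]\to\End(E)$.

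Define endomorphisms $\lambda$ of $F$ and $\Phi$ of $F^\pm$ as follows. A symbol from $\Sigma$ or $\Proj$ is sent to the corresponding prefixed symbol, and the image of a prefixed symbol is given by \eqref{eq:closure}. These endomorphisms are compatible with evaluation.

Let $\RR\subseteq\FF_3[F^\pm]$ be a finite set of elements evaluating to $0$, and let $\QQ\subseteq F$ be a set of elements evaluating to $1$. We require $\QQ$ to include the identities \eqref{eq:closure} on all permutation generators, and $\RR$ to include the case $\varphi=\psi=\Phi$ on all projection generators.

\begin{definition}[Cover, ring]
The \emph{cover} is the group
\[
A=F/\langle\!\langle\QQ\cup\lambda(\QQ)\cup\Phi(\QQ)\rangle\!\rangle .
\]
Let $A^\pm$ be the corresponding quotient of $F^\pm$. Let $R$ be the quotient of $\FF_3[A^\pm]$ by the ideal generated by $\RR\cup\Phi(\RR)$, and let $\Gamma\le R^\times$ be the image of $A$.
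\end{definition}

\begin{lemma}
The maps $\lambda$ and $\Phi$ induce endomorphisms of $A$, and $\Phi$ induces an endomorphism of $R$. Evaluation induces a homomorphism $R\to\End(E)$.
\end{lemma}

\begin{proof}
Modulo $\QQ$, the identities \eqref{eq:closure} hold on generators and hence on all of $F$. So for $w\in\QQ$, the element $\varphi\psi(w)$ is congruent to a conjugate of $\lambda(w)$ or $\Phi(w)$. The same argument applies to $\RR$. The last claim holds because evaluation is compatible with $\lambda$ and $\Phi$.
\end{proof}

We will specify $\Proj$, $\Sigma$, $\RR$, and $\QQ$ as we go, using the following convention. Each result holds for all data containing the items required up to that point.

\textbf{Convention:} To \emph{impose} an identity in $R$ or in $A$ is to put it in $\RR$ or $\QQ$. We only do this for identities that are true after evaluation. In an imposed identity, $p$ and $p'$ range over the permutation generators and their inverses, $b$ over the projection generators, and $r$ and $r'$ over both. To \emph{name} a permutation or a projection is to put it in $\Sigma$ or $\Proj$. To name any other admissible map $f$, write $f=\sum g_jb_j$ as in Lemma~\ref{lem:pieces}, name the $g_j$ and $b_j$, and impose that the $b_j$ are pairwise orthogonal and that the $g_jb_jg_j^{-1}$ are too. Then $f$ and $f^*$ also denote the elements $\sum g_jb_j$ and $\sum b_jg_j^{-1}$ of $R$. To name a conjugate $\ad(c)\lambda$ of $\lambda$ is to name $c$, which makes it an endomorphism of $A$.

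There is no circularity, because the data can be fixed in the order $\Proj$, $\Sigma$, $\RR$, $\QQ$. We name finitely many maps. They do not depend on the data, except for two families of permutations, in Propositions~\ref{prop:descent} and~\ref{prop:generation}, that depend only on $\Proj$. The identities imposed in $R$ depend only on $\Proj$ and $\Sigma$, and those imposed in $A$ only on $\Proj$, $\Sigma$, and $\RR$. They are finite in number, apart from the defining relators of the group $H$ in Proposition~\ref{prop:structure}.

To begin, name $s_0$ and $s_1$ and impose \eqref{eq:recursion} in $R$. The wreath recursion then holds for every element of $R$, since both sides are ring homomorphisms. Next, for $q=2$ and $q=3$, name the conjugates of $\lambda$ from Proposition~\ref{prop:diagonal}. Impose their diagonal relations in $A$ on generators, so that they hold on all of $A$.

Finally, name $\lambda'$ and $\lambda''$, and put $\mu(a)=\lambda''(a)\lambda'(a)^{-1}$ for $a\in A$. Impose $[\mu(p),\lambda'(p')]=1$ in $A$ and $\mu(p)=p\oplus1$ in $R$. Then $\mu$ is an endomorphism of $A$, it lifts $\gamma\mapsto\gamma\oplus1$, and we have the diagonal relation
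\begin{equation}\label{eq:corner}
\lambda''=\mu\cdot\lambda' .
\end{equation}

\subsection{The Thompson-like group}

Call an isometry $d$ \emph{reducing} if $dd^*$ commutes with $\Phi(f)$ for every admissible $f$. Whenever we name a reducing isometry, we impose $d^*d=1$ and $dd^*\Phi(r)=\Phi(r)dd^*$ in $R$. This makes $r\mapsto d^*\Phi(r)d$ a unital ring endomorphism of $R$.

\begin{lemma}\label{lem:commute}
The $\Gamma$-conjugates of the projection generators commute in $R$.
\end{lemma}

\begin{proof}
An isomorphism $M\cong\Omega\times\Omega$ gives second coordinates $\Omega=\Z\times\Omega\times\Omega$. Fix an embedding $\omega\mapsto\overline\omega$ of $\Omega$ in $L$. Define reducing isometries from these coordinates to the coordinates $\Z\times L\times\Omega$ by
\[
d_1(i,\omega,\omega')=(i,\overline{\omega'},\omega),\qquad d_2(i,\omega,\omega')=(i,\overline\omega,\omega').
\]
Then $\Phi_j(r)=d_j^*\Phi(r)d_j$ applies $r$ to the $j$th copy of $\Omega$. Let $\Delta$ be the isometry sending $\omega\in\Omega_i$ to $(i,\omega,\omega)$. Name $d_1$, $d_2$, and $\Delta$, and impose in $R$ that $\Delta^*\Delta=1$, that $\Phi_1(r)$ commutes with $\Phi_2(r')$, and that
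\[
\Phi_1(p)\Phi_2(p)\Delta=\Delta p,\qquad \Phi_1(b)\Delta=\Phi_2(b)\Delta=\Delta b .
\]

The first displayed identity extends to all $\gamma\in\Gamma$. If $b'=\gamma b\gamma^{-1}$, then $\Phi_j(b')$ is the conjugate of $\Phi_j(b)$ by $\Phi_1(\gamma)\Phi_2(\gamma)$, so $\Phi_j(b')\Delta=\Delta b'$. For two such conjugates we get
\[
\Delta b'b''=\Phi_1(b')\Phi_2(b'')\Delta=\Phi_2(b'')\Phi_1(b')\Delta=\Delta b''b' .
\]
Now multiply on the left by $\Delta^*$.
\end{proof}

Let $B$ be the Boolean algebra of idempotents of $R$ generated by these conjugates. Let $\Inv\subseteq R$ be the set of finite sums $f=\sum\gamma_jb_j$, with $\gamma_j\in\Gamma$ and $b_j\in B$, such that the $b_j$ are pairwise orthogonal and the $\gamma_jb_j\gamma_j^{-1}$ are too. Put $f^*=\sum b_j\gamma_j^{-1}$. The \emph{domain} $f^*f=\sum b_j$ is the least $b\in B$ with $fb=f$, and the \emph{range} $ff^*$ is the least $b\in B$ with $bf=f$. So the domain and range, and hence $f^*$, depend only on $f$.

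The set $\Inv$ contains all named maps. It is closed under products, under $*$, under $\Phi$, and under sums of elements with orthogonal domains and orthogonal ranges. Also $f^*Bf\subseteq B$ for $f\in\Inv$.

\begin{definition}[Thompson-like group]
The \emph{Thompson-like group} of the cover is
\[
T=\{f\in\Inv\mid f^*f=ff^*=1\}=\Inv\cap R^\times .
\]
\end{definition}

Thus $T$ consists of the elements that are piecewise in $\Gamma$, much as a R\"over--Nekrashevych group consists of the homeomorphisms that are piecewise given by a self-similar group.

\subsection{Relations in the ring}

Many more relations may hold in $\Gamma$ than in $A$. The next result says that they all become true in $A$ after applying $\lambda$.

\begin{proposition}\label{prop:descent}
If $a\in A$ has trivial image in $\Gamma$, then $\lambda(a)=1$ in $A$.
\end{proposition}

\begin{proof}
Fix an isomorphism $M\cong(E^3\times L)^\circ$. The elementary matrices $1+e_{ij}$ act on $E^3$ preserving grades. Diagonal matrices whose entries are admissible permutations, or operators $1+b$ for projections $b$, act boundedly. So these matrices define constant elements of $\Perm$, to which we apply $\lambda$. Let $x_{ij}$ be the element obtained from $1+e_{ij}$, and $\kappa_i(g)$ the one obtained from the diagonal matrix with $g$ in position $i$ and $1$ elsewhere.

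By Corollary~\ref{cor:conjugate}, each $\kappa_i\colon\Perm\to\Perm$ is conjugate to $\lambda$. Next let $\Perm\times\Perm$ act through $\diag(g,h,1)$ or through $\diag(g,h,g)$. In both cases the resulting graded set contains, and is $\preceq$, the disjoint union of two copies of $\Omega$, one for each factor. So Corollary~\ref{cor:conjugate} also gives $y\in\Perm$ with
\begin{equation}\label{eq:y}
y\kappa_1(g)y^{-1}=\kappa_1(g)\kappa_3(g),\qquad y\kappa_2(g)y^{-1}=\kappa_2(g)\qquad(g\in\Perm).
\end{equation}

Name $y$, the $x_{ij}$, the $\kappa_i$, and the permutations $\kappa_i(\iota_b)$ for all projection generators $b$. Imposing $\kappa_i(\iota_b)^2=1$ gives homomorphisms $\kappa_i\colon A^\pm\to A$. Impose in $A$, on generators, that their images commute pairwise, that \eqref{eq:y} holds, and that $w=x_{12}x_{21}^{-1}x_{12}$ conjugates $\kappa_1$ to $\kappa_2$. For $\{i,j,k\}=\{1,2,3\}$ and generators $a$ of $A^\pm$, also impose
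\begin{gather*}
[x_{ij},\kappa_i(a)\kappa_j(a)]=[x_{ij},\kappa_k(a)]=1,\\
x_{ij}^3=[x_{ij},x_{ik}]=[x_{ij},x_{kj}]=1,\qquad [x_{ik},x_{kj}]=x_{ij}.
\end{gather*}

For $a\in A^\pm$ put $x_{ij}(a)=\kappa_i(a)x_{ij}\kappa_i(a)^{-1}$. Conjugation by $\kappa_1(a_1)\kappa_2(a_2)\kappa_3(a_3)$ takes $x_{ij}(a)$ to $x_{ij}(a_iaa_j^{-1})$. Conjugating the imposed relations, we see that $x_{ij}(a)$ commutes with every $x_{ik}(a')$ and with $x_{kj}$, and that $x_{ij}(a')=[x_{ik}(a'),x_{kj}]$. Hence $x_{ij}(a)$ commutes with $x_{ij}(a')$. So $x_{ij}$ extends to a homomorphism from the additive group of $\FF_3[A^\pm]$ to $A$, and by the conjugation formula its kernel is a two-sided ideal.

Each $\xi\in\RR\cup\Phi(\RR)$ acts as $0$ on $E$, so the words $x_{12}(\xi)$ and $x_{21}(\xi)$ evaluate to $1$. Impose that they are trivial in $A$. Then $x_{12}$ and $x_{21}$ factor through $R$.

Now suppose $a\in A$ has trivial image in $R$. Then $\kappa_1(a)$ commutes with $x_{12}$ and $x_{21}$, hence with $w$, and so $\kappa_1(a)=\kappa_2(a)$. Conjugating by $y$ gives $\kappa_1(a)\kappa_3(a)=\kappa_2(a)$. Thus $\kappa_3(a)=1$, and so $\lambda(a)=1$.
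\end{proof}

\subsection{Direct factors and central elements}

Fix a countable group $K$. We will use the classical embedding theorems.

\begin{cit}[\cite{hnn49,higman61}]\label{cit:higman}
Every countable group embeds in a finitely generated group, and every countable recursively presented group embeds in a finitely presented group.
\end{cit}

\begin{proposition}\label{prop:structure}
The group $T$ has a direct factor $G$ such that $G\cong G\times G$, the group $K$ embeds in $G$, and $\Lambda$ embeds in the center of $G$. If $K$ is recursively presented, this requires only finitely many identities.
\end{proposition}

\begin{proof}
\emph{Automorphisms.} A permutation $\theta$ of $\Z$ acts on $\Omega=\Z\times M$ by permuting the fibers. The isometry $d_\theta$ that sends $\omega\in\Omega_i$ to $(i,\ell_0,\theta^{-1}\omega)$ is reducing, and $d_\theta^*\Phi(f)d_\theta=\theta f\theta^{-1}$ for admissible $f$. We use four permutations: $\theta_1(i)=i+1$, the transposition $\theta_2=(0~1)$, and permutations $\alpha$ and $\beta$ that take the set of negative integers onto its even and odd parts respectively.

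For $\theta$ among these and their inverses, name $d_\theta$ and define $\widehat\theta(r)=d_\theta^*\Phi(r)d_\theta$ on $R$. Impose on generators that $\widehat\theta$ and $\widehat{\theta^{-1}}$ are mutually inverse. Then $\widehat\theta$ is an automorphism of $R$ that preserves $\Inv$, and hence $T$.

\emph{The direct factor.} Name the projections $e$, $e_1$, $e_2$ onto the unions of the negative, the negative even, and the negative odd fibers. Impose in $R$
\[
er=re,\qquad \widehat\alpha(e)=e_1,\qquad \widehat\beta(e)=e_2,\qquad e=e_1+e_2,\qquad e_1e_2=0 .
\]
These three idempotents are central and lie in $B$. For any central $b\in B$ and any $g,g'\in T$, we have $gb+g'(1-b)\in T$. It follows that the group $G=Te$ is a direct factor of $T$, and that $G\cong Te_1\times Te_2$. The automorphisms $\widehat\alpha$ and $\widehat\beta$ identify $G$ with these two factors, so $G\cong G\times G$.

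\emph{The subgroups.} Let $a_0,a_1,\ldots$ be the generators in a recursive presentation of $\Lambda$. Let $z\in\Perm$ act on $\Omega_i$ as $a_i$ for $i\ge0$, and trivially for $i<0$. It commutes with all admissible maps. Computably choose words $\tau_k$ and $\tau_k'$ in $\theta_1,\theta_2$ representing the transpositions $(-1~k)$ and $(-2~k)$. Then
\[
w_k=(\tau_kz\tau_k^{-1})(\tau_k'z\tau_k'^{-1})^{-1}
\]
acts as $a_k$ on $\Omega_{-1}$, as $a_k^{-1}$ on $\Omega_{-2}$, and trivially elsewhere. Let $K_0$ be the group with generators $z,\theta_1,\theta_2$ whose relators are those of $\Lambda$, written in the words $w_k$. It is recursively presented and acts on $\Omega$ by isomorphisms.

Embed $K_0*K$ in a finitely generated group $H$, which we take to be finitely presented if $K$ is recursively presented. Identify $M$ with the large set $(H\times_{K_0}\Omega)\sqcup(H\times M)$. This gives a faithful action $\rho$ of $H$ by constant permutations. Let $d$ be the isometry sending $\omega\in\Omega_i$ to $(i,[1,\omega])$. Name $z$, $d$, and the $\rho(h)$ for $h$ in a finite generating set of $H$. Impose the defining relators of $H$ in $A$, so that $\rho$ lifts to $H\to A$. In $R$ impose, for $\theta\in\{\theta_1,\theta_2\}$,
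\[
zr=rz,\quad d^*d=1,\quad \rho(z)d=dz,\quad \widehat\theta(\rho(h))=\rho(h),\quad \widehat\theta(d)=\rho(\theta)^{-1}d .
\]

The homomorphism $h\mapsto\rho(h)e$ from $H$ to $G$ is injective, as we see by evaluating on $\Omega_{-1}$. So $K$ embeds in $G$.

A word $\tau$ in $\theta_1,\theta_2$ defines an automorphism $\widehat\tau$ of $R$ with $\widehat\tau(d)=\rho(\tau)^{-1}d$. Applying it to $\rho(z)d=dz$ gives $\rho(\tau z\tau^{-1})d=d\,\widehat\tau(z)$. The elements $z_k=\widehat{\tau_k}(z)\,\widehat{\tau_k'}(z)^{-1}$ are central in $T$ and satisfy $\rho(w_k)d=dz_k$. Since $d^*d=1$, they satisfy the relations of $\Lambda$. Hence $a_k\mapsto z_ke$ defines a homomorphism from $\Lambda$ to the center of $G$. Evaluating on $\Omega_{-1}$ shows that it is injective.
\end{proof}

\section{The complex of disks}\label{sec:disks}

\begin{definition}[Disk complex]
A \emph{disk} is an element $f\in\Inv$ with $f^*f=1$. Two disks are \emph{disjoint} if their ranges are orthogonal. The \emph{disk complex} $\Disk$ has a simplex for each finite non-empty set of pairwise disjoint disks for which some further disk is disjoint from all of them.
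\end{definition}

The group $T$ acts on $\Disk$ by left multiplication. If $f$ and $h$ are disks, we call $fh$ a \emph{subdisk} of $f$. Its range lies in that of $f$.

\subsection{Separating disks}

The following is the only place where we use boundedness.

\begin{lemma}\label{lem:separate}
Any finitely many disks have pairwise disjoint subdisks.
\end{lemma}

\begin{proof}
Choose isometries $u$ and $v$ of $\Omega$ such that, for all $\omega$,
\[
\gr(u\omega)=\{0\}\cup(\gr(\omega)+1),\qquad \gr(v\omega)=\{0\}\cup\big((\gr(\omega)\setminus\{0\})+1\big).
\]
Let $D$ be the projection onto the set of all $(i,\ell_k,\omega)$ with $\omega\in\Omega_i$ and $k\in\gr(\omega)$. Name $u$, $v$, and $D$, and put $D_k=(s_1^*)^kDs_1^k$ and $P_k=s_0^*D_ks_0$. These lie in $B$, and $P_k$ evaluates to the projection onto $\{\omega\mid k\in\gr(\omega)\}$.

Let $C\ge1$ bound the distance that any permutation generator moves grades. Impose in $R$ the identities $P_0=1$, $P_1v=0$, and
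\begin{gather*}
D_1\Phi(u)=\Phi(u)D_0,\qquad D_2\Phi(v)=\Phi(v)D_1,\\
\Phi(p)D_C\Phi(p)^{-1}(1-D_0)(1-D_1)\cdots(1-D_{2C})=0 .
\end{gather*}

The range of $s_1^ks_0$ commutes with $B$ by Lemma~\ref{lem:commute}, and with $\Phi(R)$ by the wreath recursion. So $x\mapsto(s_1^ks_0)^*x(s_1^ks_0)$ is a homomorphism on the ring generated by $B$ and $\Phi(R)$. It sends $\Phi(r)$ to $r$ and $D_j$ to $P_{k+j}$. Thus for every $k\ge0$ we have in $R$
\[
P_{k+1}u=uP_k,\qquad P_{k+2}v=vP_{k+1},\qquad pP_{k+C}p^{-1}\le P_k\vee\cdots\vee P_{k+2C}.
\]
The first two identities give $P_ku^k=u^k$, and $P_jv^{2k}=0$ for $1\le j\le2k$. Put $Q_k=P_1\vee\cdots\vee P_{2k}$. The third identity shows by induction that $\gamma P_k\gamma^{-1}\le Q_k$ whenever $\gamma\in\Gamma$ has word length less than $k/C$. So for any $f\in\Inv$ and all large $k$ we have $fP_k=Q_kfP_k$, and therefore
\[
(v^{2k})^*fu^k=(v^{2k})^*Q_kfP_ku^k=0 .
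\]

Given disks $f_1$ and $f_2$, take $f=f_1^*f_2$ to see that $f_1v^{2k}$ and $f_2u^k$ are disjoint. For more disks, treat the pairs one at a time.
\end{proof}

\subsection{Stabilizers and contractibility}

\begin{lemma}\label{lem:action}
For each $n$, the group $T$ is transitive on ordered $n$-simplices of $\Disk$, with stabilizers isomorphic to $T$. The stabilizer of the vertex $s_1$ is $T\oplus1$. The link of each vertex is isomorphic to $\Disk$.
\end{lemma}

\begin{proof}
Let $f_0,\dots,f_n,f$ be pairwise disjoint disks, and let $b\in B$ be the complement of the sum of their ranges. Since $\Phi(b)=b\oplus\Phi(b)$, the element $h=s_1\Phi(b)+(1-\Phi(b))$ is a disk with range $1-s_0bs_0^*$. So $f_{n+1}=bs_0^*+fh^*$ is a disk with range $b+ff^*$. Thus every ordered simplex $(f_0,\dots,f_n)$ can be completed by one disk so that the ranges partition $1$.

Given two completed simplices, the element $\sum f_j'f_j^*\in T$ takes one to the other. The stabilizer of $(f_0,\dots,f_n)$ consists of the elements
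\[
\sum_{j\le n}f_jf_j^*+f_{n+1}gf_{n+1}^*\qquad(g\in T).
\]
When $n=0$, the map $h\mapsto f_1h$ is an isomorphism from $\Disk$ to the link of $f_0$.
\end{proof}

\begin{proposition}\label{prop:contractible}
The complex $\Disk$ is contractible.
\end{proposition}

\begin{proof}
It is non-empty. Suppose that it is $(n-1)$-connected for some $n\ge0$, and let $X$ be a finite subcomplex of dimension at most $n$. By Lemma~\ref{lem:separate}, the vertices of $X$ have pairwise disjoint subdisks. After multiplying one of these subdisks on the right by $s_0$, they span a simplex. Replace the vertices of $X$ by these subdisks one at a time. Each stage is a simplicial map $X\to\Disk$ that is injective on simplices, and the last one is null-homotopic.

It remains to check that changing the image of one vertex $x$ from $f$ to $fh$ does not change the homotopy class. The link of $x$ has dimension less than $n$, and it maps into the link of $f$, which is $(n-1)$-connected by Lemma~\ref{lem:action}. So the map on the link of $x$ extends to a map from the star of $x$ into the link of $f$. The link of $f$ lies in both the star of $f$ and the star of $fh$, and these stars are contractible. Hence both of our maps on the star of $x$ are homotopic to this extension, relative to the link of $x$. This proves that $\Disk$ is $n$-connected.
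\end{proof}

\subsection{Generation}

\begin{proposition}\label{prop:generation}
We have $T=\Gamma$. In particular $T$ is finitely generated.
\end{proposition}

\begin{proof}
For a binary word $w$, let $s_w$ be the corresponding product of $s_0$ and $s_1$. The sums $\sum s_{w_j'}s_{w_j}^*$, where $(w_j)$ and $(w_j')$ list the leaves of two finite binary trees, form the image in $T$ of Thompson's group $V$. This group is finitely generated \cite{cfp96}. Name its generators and impose their expressions in $R$, so that its image lies in $\Gamma$.

Let $t_1,\dots,t_5$ be $s_0,s_{10},s_{110},s_{1110},s_{1111}$, and write $\diag(g_1,\dots,g_5)=\sum t_jg_jt_j^*$. Using $\mu$ and $V$, we see that this lies in $\Gamma$ when all the $g_j$ do. For $\sigma$ in the alternating group $A_5$ and $b\in B$, put
\[
\sigma^b=\sum_j\big(t_{\sigma(j)}bt_j^*+t_j(1-b)t_j^*\big)\in T .
\]
For each projection generator $b$, name the permutations $\sigma^b$ and impose these expressions in $R$.

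We claim that $\sigma^b\in\Gamma$ for all $\sigma\in A_5$ and $b\in B$. The set of $b$ for which this holds contains $1$ and the projection generators. It is invariant under $\Gamma$, by conjugating with $\diag(\gamma,\dots,\gamma)$. It is closed under complements since $\sigma^b\sigma^{1-b}=\sigma^1$. It is closed under products since $[\sigma^b,\tau^{b'}]=[\sigma,\tau]^{bb'}$ and $A_5$ is perfect. This proves the claim.

Now let $g=\sum\gamma_jb_j\in T$, and note that $g\oplus1=\diag(g,1,1,1,1)$. Since $gb_j=\gamma_jb_j$, the conjugates of $\sigma^{b_j}$ by $g\oplus1$ and by $\gamma_j\oplus1$ agree, so they lie in $\Gamma$. Multiplying over $j$ gives $[g\oplus1,\sigma^1]\in\Gamma$. For $\sigma=(1~2~3)$ this says that $\diag(g,g^{-1},1,1,1)\in\Gamma$.

Apply this with $\Phi(g)$ in place of $g$. By the wreath recursion, the elements
\[
\diag(\Phi(g),\Phi(g)^{-1},1,1,1)\quad\text{and}\quad\diag(\Phi(g),\Phi(g)^{-1},g,1,1)
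\]
are conjugate under $V$. So $\Gamma$ contains $\diag(1,1,g,1,1)$, and hence $g\oplus1$.

We have shown that $\Gamma$ contains the stabilizer of $s_1$. It also contains an element of $V$ taking $s_1$ to the adjacent vertex $s_{00}$. Since $\Disk$ is connected and $T$ is transitive on ordered edges, these generate $T$.
\end{proof}

This completes the choice of data. Propositions~\ref{prop:descent} and~\ref{prop:generation} show that $\lambda$, and hence $\mu$, induces a homomorphism $T\to A$. Composing with $A\to T$, we get:

\begin{corollary}\label{cor:summary}
The map $\lambda$ and its named conjugates induce endomorphisms of $T$. They satisfy \eqref{eq:corner} and the diagonal relations of Proposition~\ref{prop:diagonal} for $q=2,3$. The endomorphism $\mu(g)=g\oplus1$ of $T$ factors through $A$.\qed
\end{corollary}

\section{Finiteness properties}\label{sec:fin}

The vertex stabilizers in $\Disk$ are copies of $T$ itself, so Brown's criterion does not apply directly. Instead we show that whatever could obstruct finiteness for a stabilizer dies in the whole group.

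\subsection{Finite presentability}

\begin{cit}[\cite{brown84}]\label{cit:brown}
Let a group act on a simply connected simplicial complex, transitively on vertices, with finitely many orbits of edges and triangles, and with finitely generated edge stabilizers. Then the group is obtained from a vertex stabilizer by adding finitely many generators and finitely many relations.
\end{cit}

\begin{proposition}\label{prop:fp}
If $K$ is recursively presented then $T$ is finitely presented.
\end{proposition}

\begin{proof}
In this case $\QQ$ is finite, so $A$ is finitely presented. By Section~\ref{sec:disks} and Citation~\ref{cit:brown}, $T$ is obtained from $T\oplus1$ by adding finitely many generators and relations. By Corollary~\ref{cor:summary}, the inclusion factors as $T\oplus1\to A\to T$. Add the same generators, and the images of the same relations, to $A$. We get a finitely presented group $A'$ and homomorphisms $T\to A'\to T$ whose composite is the identity. A retract of a finitely presented group is finitely presented.
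\end{proof}

\subsection{Higher dimensions}

For a set $I$ and a group $H$, put
\[
\Obs_n^I(H)=H_n\Big(H;\prod_I\Z H\Big).
\]
This is a functor of $H$, where a homomorphism acts on both the group and the coefficients.

\begin{cit}[Bieri--Eckmann {\cite{bierieckmann74}; see \cite[Section~VIII.4]{brown82}}]\label{cit:BE}
If $H$ is of type $\FP_n$, then $H_k(H;-)$ commutes with direct products for $k<n$. If $H$ is finitely generated and $\Obs_k^I(H)=0$ for all $I$ and all $1\le k\le n$, then $H$ is of type $\FP_{n+1}$.
\end{cit}

The next lemma is a version, for this functor, of the additivity lemma in \cite{bartholdi26}.

\begin{lemma}\label{lem:additive}
Let $H$ be of type $\FP_n$, with $n\ge1$. If endomorphisms of $H$ satisfy a diagonal relation $\varphi=\varphi_1\cdot\varphi_2$, then $\varphi_*=\varphi_{1*}+\varphi_{2*}$ on $\Obs_n^I(H)$.
\end{lemma}

\begin{proof}
Let $i_1,i_2,\delta\colon H\to H\times H$ be the two inclusions and the diagonal, and let $\pi_1,\pi_2$ be the projections. It suffices to prove $\delta_*=i_{1*}+i_{2*}$.

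For an abelian group $N$ put $\Theta(N)=H_n(H;\prod_I(\Z H\otimes N))$. This is an additive functor. By Citation~\ref{cit:BE}, the homology of $H\times1$ with coefficients in $\prod_I\Z[H\times H]$ is $\prod_I\Z H$ in degree $0$ and vanishes in degrees strictly between $0$ and $n$. In degree $n$ it is $\Theta(\Z H)$. The Lyndon--Hochschild--Serre spectral sequence therefore gives an exact sequence
\[
\Theta(\Z H)_H\longrightarrow\Obs_n^I(H\times H)\xrightarrow{\ \pi_{2*}\ }\Obs_n^I(H).
\]

Let $h_1,\dots,h_m$ generate $H$. Left multiplication by the $h_j-1$ gives an exact sequence $(\Z H)^m\to\Z H\to\Z\to0$. It is split as a sequence of abelian groups, so it stays exact under $\Theta$. Thus the augmentation identifies $\Theta(\Z H)_H$ with $\Theta(\Z)=\Obs_n^I(H)$, and the inverse is induced by $\Z\to\Z H$. It follows that the kernel of $\pi_{2*}$ is the image of $i_{1*}$.

Given $x\in\Obs_n^I(H)$, we can now write $\delta_*x-i_{2*}x=i_{1*}x'$ for some $x'$. Applying $\pi_{1*}$ gives $x'=x$, since the trivial homomorphism induces zero.
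\end{proof}

\begin{proposition}\label{prop:FP}
The group $T$ is of type $\FP_\infty$.
\end{proposition}

\begin{proof}
It is of type $\FP_1$ by Proposition~\ref{prop:generation}. Suppose it is of type $\FP_n$. By Citation~\ref{cit:BE}, we need to show that $\Obs_n^I(T)=0$ for every $I$.

First we claim that $\mu_*=0$ on $\Obs_n^I(T)$ for every $I$. By Corollary~\ref{cor:summary}, Lemma~\ref{lem:additive}, and Proposition~\ref{prop:diagonal}, for each $q\in\{2,3\}$ there is $c\in T$ with $q\ad(c)_*\lambda_*=0$. Since $\ad(c)_*$ is invertible, $2\lambda_*=3\lambda_*=0$. So $\lambda_*=0$, and hence $\lambda'_*=\lambda''_*=0$. Now \eqref{eq:corner} and Lemma~\ref{lem:additive} give $\mu_*=0$.

Put $T_0=T\oplus1$ and $N=\prod_I\Z T$. We claim next that $H_n(T_0;N)\to H_n(T;N)$ is zero. Write $\Z T=\bigoplus_t\Z T_0\,t$, with $t$ running over coset representatives. A given cycle involves finitely many elements of $N$, and so involves finitely many $t$ in each coordinate $i\in I$. Let $I'$ be the set of pairs $(i,t)$ that occur. Then our cycle comes from a class in $\Obs_n^{I'}(T_0)$, via the map of $T$-modules
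\[
\prod_{I'}\Z T\to N,\qquad (x_{i,t})\mapsto\Big(\sum_tx_{i,t}\,t\Big)_{i\in I}.
\]
That class already dies in $\Obs_n^{I'}(T)$, because $\mu$ is an isomorphism onto $T_0$ and $\mu_*=0$. This proves the claim.

Finally, let $C_j$ be the free abelian group on the $(j+1)$-tuples of vertices, with repetitions allowed, that span a simplex of $\Disk$. By Proposition~\ref{prop:contractible}, $C_*$ is a resolution of $\Z$. By Lemma~\ref{lem:action}, each $C_j$ is a permutation module with finitely many orbits, whose stabilizers $T_\sigma$ are isomorphic to $T$. Consider the spectral sequence \cite[Chapter~VII]{brown82}
\[
E^1_{jk}=\bigoplus_\sigma H_k(T_\sigma;N)\Longrightarrow H_{j+k}(T;N),
\]
where $\sigma$ runs over orbit representatives in degree $j$. Since the $T_\sigma$ are of type $\FP_n$, the rows $0<k<n$ vanish. For the same reason the row $k=0$ is the complex $\prod_IC_*$, which is exact in positive degrees. Hence $E^1_{0n}=H_n(T_0;N)$ maps onto $H_n(T;N)$. By the second claim, $\Obs_n^I(T)=0$.
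\end{proof}

\subsection{The main results}

\begin{theorem}\label{thrm:square}
Every countable group $K$ embeds in a group $G$ of type $\FP_\infty$ such that $G\cong G\times G$ and the center of $G$ contains every countable abelian group. If $K$ is recursively presented then $G$ can be taken to be of type $\F_\infty$.
\end{theorem}

\begin{proof}
Take the direct factor $G$ of $T$ from Proposition~\ref{prop:structure}. Type $\FP_\infty$ and finite presentability both pass to retracts, so Propositions~\ref{prop:FP} and~\ref{prop:fp} give the finiteness properties.
\end{proof}

\begin{theorem}\label{thrm:center}
There is a group of type $\F_\infty$ whose center contains every countable abelian group. It can be chosen to be isomorphic to its direct square and to contain every finitely presented group.
\end{theorem}

\begin{proof}
Effectively list all finite presentations, and let $K$ be the free product of the groups they define. This group is recursively presented, so Theorem~\ref{thrm:square} applies.
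\end{proof}

\end{document}
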